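\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand\C{\mathbb{C}}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\N{\mathbb{N}}
\newcommand\T{\mathbb{T}}
\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cL{\mathcal{L}}
\newcommand\cP{\mathcal{P}}
\newcommand\fk{\mathfrak{k}}
\newcommand\sa{\mathrm{sa}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Char}{\operatorname{Char}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}

\title[Characters of unitary groups without continuity]{Characters of unitary groups of
operator algebras without continuity}
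\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the indecomposable characters of the unitary group, regarded as a discrete group,
of every infinite dimensional unital simple $C^*$-algebra.
This proves the conjecture of Enomoto and Izumi for connected unitary groups, and it gives
operator algebraic superrigidity for the projective unitary groups of II$_1$ factors.
\end{abstract}

\maketitle

\section{Introduction}
For most infinite groups the irreducible unitary representations admit no reasonable classification,
whereas the representations generating finite factors often do.
Up to quasi-equivalence these are determined by their traces, which leads to the following notion.

\begin{definition}
A \textit{character} of a group $G$ is a positive definite function $\chi$ on $G$ that is constant
on conjugacy classes and satisfies $\chi(1)=1$.
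\textit{No continuity is assumed}, even if $G$ has a natural topology.
The characters form a convex set $\Char(G)$, and the members of its extreme boundary $\ex\Char(G)$
are called \textit{indecomposable}.
\end{definition}

Many classification results follow one of two patterns.
The first goes back to Thoma \cite{Th} for the infinite symmetric group, and to Voiculescu \cite{V},
Vershik--Kerov \cite{VK} and Boyer \cite{Bo} for $U(\infty)$.
Here the group is approximated by compact subgroups, and its continuous indecomposable characters
are given by product formulas.
Enomoto and Izumi \cite{EI} found such formulas for the unitary groups of unital simple AF algebras,
of a class of $C^*$-algebras of tracial rank zero, and of II$_1$ factors.
They conjectured that, for every unital simple $C^*$-algebra $A$, each norm continuous
indecomposable character of the unitary group $U(A)$ is a product of extreme tracial states,
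conjugates of such states, and a homomorphism into $\T$.
They singled out the Jiang--Su algebra as the first open case.
Their method needs many finite dimensional subalgebras, as does the recent proof of the UHF case
by Nessonov--Ngo \cite{NN}.

The second pattern is character rigidity, which concerns discrete groups.
It was proved by Bekka \cite{Be} for $SL_n(\Z)$ with $n\geq3$, and later for many other linear groups
(see \cite{PT}, \cite{Pe}, \cite{BH}).
It says that an indecomposable character either has an evident source or vanishes off the center.

We show that both patterns occur together for unitary groups of simple $C^*$-algebras.
The product formula holds with no regularity assumption on the algebra,
and it can be deduced from the abstract group structure alone.

Let $A$ be a unital $C^*$-algebra.
We write $T(A)$ for its set of tracial states, $U(A)_0$ for the identity component of $U(A)$
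in the norm topology, and $DU(A)_0$ for the commutator subgroup of $U(A)_0$, with no closure taken.
Let $G$ be a group with $U(A)_0\subset G\subset U(A)$.
We call a function on $G$ \textit{standard} if it has the form
\begin{equation}\label{standard}
\psi\prod_{i=1}^p\tau_i\prod_{j=1}^q\overline{\tau'_j},\qquad
\tau_i,\tau'_j\in\ex T(A),\quad p,q\geq0,\quad \psi\in\ex\Char(G/DU(A)_0).
\end{equation}
For $G=U(A)_0$, the factor $\psi$ is just a homomorphism into $\T$.
For an arbitrary homomorphism $\omega:\T\to\T$, let $\widetilde\omega$ be the function on $G$
that equals $\omega$ on the scalars and is zero elsewhere.

\begin{theorem}\label{main1}
Let $A$ be an infinite dimensional unital simple $C^*$-algebra, and let $U(A)_0\subset G\subset U(A)$.
Then $\ex\Char(G)$ consists exactly of the standard functions and the functions $\widetilde\omega$.
\end{theorem}

We do not assume separability, exactness, comparison, or the existence of projections.
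Simplicity can also be relaxed, with congruence subgroups taking the place of the center.
For a maximal ideal $J$ of $A$, put $G(J)=G\cap(\C1+J)$.

\begin{theorem}\label{main2}
Let $A$ be a unital $C^*$-algebra without non-zero finite dimensional representations, and let
$U(A)_0\subset G\subset U(A)$.
Every standard function is an indecomposable character of $G$.
Every other indecomposable character of $G$ vanishes outside $G(J)$ for some maximal ideal $J$.
\end{theorem}

\begin{cor}\label{continuous}
For $A$ and $G$ as in Theorem \ref{main2}, the norm continuous indecomposable characters of $G$ are
the functions \eqref{standard} with $\psi$ continuous.
\end{cor}

Thus the formula conjectured in \cite{EI} holds on $U(A)_0$ for all these algebras.
It holds on $U(A)$ whenever $U(A)/\overline{DU(A)_0}$ is abelian, and in particular for the
Jiang--Su algebra.
In general the corollary reduces the question of whether $\psi$ is multiplicative to this quotient
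group, which we do not study.

\begin{cor}\label{rigidity}
$(1)$ Let $R$ be a II$_1$ factor with trace $\tau$, and let $\Gamma$ be the discrete group $U(R)/\T$.
Then
$$\ex\Char(\Gamma)=\{|\tau|^{2p};\;p\geq0\}\cup\{\delta_1\}.$$
If $\pi$ is any homomorphism from $\Gamma$ to the unitary group of a finite factor $M$ with
$\pi(\Gamma)''=M$, then either $\pi$ extends to an isomorphism of the group von Neumann algebra
$L(\Gamma)$ onto $M$, or $\pi$ is quasi-equivalent to $u\mapsto(u\otimes\overline u)^{\otimes p}$
for some $p\geq0$.\\
$(2)$ If $A$ is a unital simple $C^*$-algebra without tracial states, then the only indecomposable
characters of the discrete group $U(A)_0/\T$ are $1$ and $\delta_1$.
\end{cor}

Part (2) applies to the Cuntz algebras, the Calkin algebra, and type III factors with separable predual.

The closest earlier results on these groups as abstract groups are those of Dowerk--Thom \cite{DT},
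Robert \cite{Ro} and Chand--Robert \cite{CR}.
It is shown in \cite{DT} that homomorphisms from $U(R)/\T$ to separable groups with a bi-invariant
metric are continuous.
In \cite{CR} it is shown that $DU(A)_0$ is simple modulo its center when $A$ is simple, and
automatic continuity results are obtained as well.
The regular representation shows that separability of the target cannot be dropped in such results.
Corollary \ref{rigidity},(1) says that among finite factor representations it is the only obstruction.
Norm continuous tensor representations of $U(A)$ are studied in \cite{BN}.

The proof has four steps.
In Section 3 we start from one non-zero value $\chi(g)$, and find a one-parameter group of rotations
that acts continuously on a non-zero central summand of the representation.
In Section 4 we deduce that $|\chi|$ is norm continuous.
As in \cite{Ro} and \cite{CR}, a formula of Rouvi\`ere turns this into a linear problem.
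In Section 5 we improve the modulus of continuity until the representation can be differentiated.
In Section 6 we extend the differential to $A^{**}$, where matrix subalgebras are plentiful and
the theorem of Enomoto and Izumi on II$_1$ factors applies.

For non-simple $A$, it remains to describe the characters supported on $G(J)$.
Example \ref{BH} shows that singular traces enter this problem already for $A=B(\ell^2)$.

\section{Preliminaries}
From now on, $A$ and $G$ are as in Theorem \ref{main2}.
We write $(g,h)=ghg^{-1}h^{-1}$ and $[a,b]=ab-ba$.
Standard facts on operator algebras can be found in \cite{Ta}.

\subsection{Characters and finite factors}
Let $\chi\in\ex\Char(G)$.
Its GNS representation $\pi$ generates a finite factor $M$, whose tracial state $\tr$ satisfies
$\chi=\tr\circ\pi$.
For $x\in M$ we have
\begin{equation}\label{average}
\tr(x)1\in\overline{\operatorname{conv}}^{\|\cdot\|_2}\{\pi(u)x\pi(u)^*;\;u\in G\},
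\end{equation}
because the element of least norm in this set is central.
Put
$$\ell(g)=\|\pi(g)-\chi(g)\|_2=(1-|\chi(g)|^2)^{1/2}.$$
The first statement below is a familiar device in character rigidity (cf.\ \cite{Be}).

\begin{lemma}\label{basic} Let $g,h\in G$.
\begin{itemize}
\item[(1)] $\limsup_{s\to0,\,s\neq0}\Re\chi((g,e^{isa}))\geq|\chi(g)|^2$ for every $a\in A_\sa$.
\item[(2)] $\inf_{u\in G}\Re\chi((g,u))\leq|\chi(g)|^2$.
\item[(3)] $\sup_{u\in G}\ell(guhu^{-1})^2\geq\ell(g)^2+\ell(h)^2-2\ell(g)^2\ell(h)^2$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) The element $x=n^{-1}\sum_{j=1}^n\pi(e^{ijsa}ge^{-ijsa})$ has trace $\chi(g)$, so
$$|\chi(g)|^2\leq\|x\|_2^2=n^{-2}\sum_{j,k}\chi((g,e^{i(k-j)sa})).$$
Let $s\to0$ and then $n\to\infty$.

(2) Apply \eqref{average} to $\pi(g^{-1})$.

(3) Write $\chi(guhu^{-1})=\chi(g)\chi(h)+c(u)$.
Then $|c(u)|\leq\ell(g)\ell(h)$, and $0$ is in the closed convex hull of the numbers $c(u)$ by
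\eqref{average}.
Hence $\inf_u\Re(\overline{\chi(g)\chi(h)}c(u))\leq0$, which gives
$\inf_u|\chi(guhu^{-1})|^2\leq|\chi(g)\chi(h)|^2+\ell(g)^2\ell(h)^2$.
\end{proof}

\subsection{Products of exponentials}
For self-adjoint $a,b$ of small norm, define $a*b=-i\log(e^{ia}e^{ib})$.
Grouping the terms of Dynkin's series by their first letter, we get
\begin{equation}\label{BCH}
a*b=a+b+[a,x]+[b,y],\qquad \|x\|,\|y\|\leq1.
\end{equation}
We need the following result of Rouvi\`ere \cite{Rou}, in the form given for $C^*$-algebras in
\cite[Theorem 7.5]{Ro}.

\begin{theorem}\label{Rouviere}
There is $\varepsilon>0$ such that for all $a,b\in A_\sa$ of norm at most $\varepsilon$, there are
$v,w\in U(A)_0$ with $e^{i(a+b)}=(ve^{ia}v^*)(we^{ib}w^*)$.
\end{theorem}

\begin{lemma}\label{corners}
Let $c_1,c_2,c_3$ be mutually orthogonal positive elements of a unital $C^*$-algebra $\cB$, and let
$x_k\in\cB$ satisfy $c_kx_k=x_kc_k=x_k$.
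Then $U(\cB)_0$ is generated by those of its elements that commute with at least one of $x_1,x_2,x_3$.
\end{lemma}

\begin{proof}
Put $c_0=1-c_1-c_2-c_3$.
For $b\in\cB_\sa$, let $b_k$ be the sum of the terms $c_lbc_m$, $0\leq l,m\leq3$, for which $k$ is
the least element of $\{1,2,3\}\setminus\{l,m\}$.
Then $b_k$ is self-adjoint, $b_kx_k=x_kb_k=0$, and $b=b_1+b_2+b_3$.
By the inverse function theorem, the image of $b\mapsto e^{ib_1}e^{ib_2}e^{ib_3}$ is a
neighborhood of $1$.
\end{proof}

\subsection{Products of traces}
The only classification result that we use is the following.

\begin{theorem}[{Enomoto--Izumi \cite[Theorem 1.5]{EI}}]\label{EI}
Let $R$ be a II$_1$ factor with trace $\tau$.
The characters $\tau^p\overline\tau^q$, $p,q\geq0$, of $U(R)$ are indecomposable, and each strongly
continuous character of $U(R)$ is a countable convex combination of them in exactly one way.
\end{theorem}

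Let $N$ be the finite part of $A^{**}$, let $Z$ be its center, and let $E:N\to Z$ be the center
valued trace.
If $N\neq0$, it is of type II$_1$, and we fix a chain $M_2\subset M_4\subset\cdots$ of unital matrix
subalgebras of $N$.
For a partition $\cP=\{z_1,\ldots,z_n\}$ of $1_N$ into non-zero central projections, put
$$K_{\cP,k}=\prod_{j=1}^nSU(z_jM_{2^k}),\qquad
\fk_{\cP,k}=\{a\in\bigoplus_{j=1}^nz_jM_{2^k};\;a=a^*,\;E(a)=0\}.$$

\begin{lemma}\label{approximation}
$(1)$ Each $a\in N_\sa$ with $E(a)=0$ is the limit, for the norm $\|E(x^*x)\|^{1/2}$, of a bounded
sequence of unitary conjugates of elements of $\bigcup_{\cP,k}\fk_{\cP,k}$.\\
$(2)$ The image of $DU(A)_0$ is strongly dense in $U(N)$.
\end{lemma}

\begin{proof}
Let $e_1,\ldots,e_m\in N$ be projections with sum $1$.
Approximate the $E(e_i)$ in norm by positive central elements with finitely many dyadic values and
sum $1$.
By comparison theory, these are the traces of projections $e'_i$ that have sum $1$ and are close to
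the $e_i$ in the norm of (1).
The $e'_i$ are simultaneously unitarily equivalent to diagonal projections in some
$\bigoplus_jz_jM_{2^k}$.
The spectral theorem now gives (1), after we subtract the center valued traces of the approximants.

We approximate a unitary in the same way, with $k$ large, and then change one eigenvalue in each
summand.
This shows that the conjugates of the perfect groups $K_{\cP,k}$ have dense union in $U(N)$.
So the commutator subgroup of $U(N)$ is dense, and (2) follows from the Kaplansky density theorem.
\end{proof}

For a tuple $\xi=(\tau_1,\ldots,\tau_p;\tau'_1,\ldots,\tau'_q)$ in $T(A)$, put
$$\chi_\xi=\prod_i\tau_i\prod_j\overline{\tau'_j},\qquad d_\xi=\sum_i\tau_i-\sum_j\tau'_j.$$
Let $\pi_\xi$ be the corresponding tensor product of GNS representations and their conjugates,
regarded as a representation of $U(A)$.
The algebra $P_\xi=\pi_\xi(U(A))''$ has a faithful normal tracial state giving $\chi_\xi$.

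\begin{lemma}\label{products}
We have $P_\xi=\pi_\xi(DU(A)_0)''$, and this is a factor if and only if all the traces in $\xi$ are
extreme.
Every standard function is an indecomposable character.
\end{lemma}

\begin{proof}
The representation $\pi_\xi$ comes from a strongly continuous representation of $U(N)$.
By Lemma \ref{approximation},(2), both algebras are equal to $\pi_\xi(U(N))''$.
Distinct extreme traces correspond to distinct II$_1$ factor summands of $N$.
So if all the traces are extreme, $P_\xi$ is a tensor product of factors by Theorem \ref{EI}.

Conversely, let $\chi_\xi$ be indecomposable, and let one of the traces be $(\sigma+\sigma')/2$.
Substituting $\sigma$ or $\sigma'$ for it does not change $\chi_\xi$.
Hence $\sigma=\sigma'$ on a neighborhood of $1$ in $U(A)$, and so on $A$.

Finally, the GNS representation $\pi_\psi$ of $\psi$ in \eqref{standard} is trivial on $DU(A)_0$.
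Thus $(\pi_\xi\otimes\pi_\psi)(G)''=P_\xi\mathbin{\overline\otimes}\pi_\psi(G)''$, which is a factor.
\end{proof}

\section{Characters on cones}
Throughout this section we fix $\chi\in\ex\Char(G)$ and a maximal ideal $J$ of $A$.
The algebra $A/J$ is unital, simple and infinite dimensional, so its irreducible images contain no
non-zero compact operators.

Let $I=(-2,1]$ and $t_+=\max\{t,0\}$.
By a \textit{cone outside $J$} we mean a $*$-homomorphism $\phi:C_0(I,M_8)\to A$ such that
$\phi(f)\notin J$ whenever $f(1)\neq0$.
We extend $\phi$ unitally to the unitization.
The unitary group of this unitization is connected, and so it is mapped into $U(A)_0$.

\subsection{Exact excision}
Since $\chi$ may be discontinuous, we cannot perturb group elements.
We therefore replace the approximate excision of \cite{AAP} by an exact identity.

\begin{lemma}\label{excision}
Suppose that the image of $g\in U(A)$ in $A/J$ has at least four points in its spectrum.
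Then there are a cone $\phi$ outside $J$ and distinct rank one projections $P,Q\in M_8$ such that
$g\phi(fP)g^*=\phi(fQ)$ for all $f\in C_0(I)$.
\end{lemma}

\begin{proof}
We first note that for $a_1,a_2\in A_+\setminus J$ there are $x_1,x_2\in A$ with
\begin{equation}\label{balance}
x_1^*a_1x_1=x_2^*a_2x_2\notin J.
\end{equation}
Indeed, choose real functions $f,m\in C_c(0,\infty)$ such that $f(a_1),f(a_2)\notin J$ and
$m(s)=s^{-1/2}$ on the support of $f$.
As $A/J$ is simple, some $w\in f(a_1)Af(a_2)$ lies outside $J$.
Take $x_1=m(a_1)w$ and $x_2=m(a_2)|w|$.

The four spectral points span a convex quadrilateral, whose diagonals meet at a point $\lambda$ with
$|\lambda|<1$.
There are real affine functions $f_1,f_2$ on $\C$, vanishing at $\lambda$, such that each quadrant
$\{\epsilon f_1>0,\;\delta f_2>0\}$, $\epsilon,\delta\in\{+,-\}$, contains one of the points.
Choose $F_{\epsilon\delta}\in C(\T)_+$ with support in that quadrant and non-zero at that point.
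We use the same symbols for these functions evaluated at $g$.

For each $\delta$, apply \eqref{balance} to $F_{+\delta}^2f_1$ and $-F_{-\delta}^2f_1$, and put
$b_\delta=F_{+\delta}x_1+F_{-\delta}x_2$.
Then $b_\delta^*f_1b_\delta=0$.
The element $\delta b_\delta^*f_2b_\delta$ dominates a positive multiple of
$x_1^*F_{+\delta}^2f_1x_1$, so it belongs to $A_+\setminus J$.
Apply \eqref{balance} to these two elements to get $y_+,y_-$, and put $b=b_+y_++b_-y_-$.
Then $b^*f_1b=b^*f_2b=0$ and $b^*|f_2|b\notin J$.
Thus the hereditary subalgebra $B=\overline{bAb^*}$ satisfies
$$B(g-\lambda)B=0,\qquad B\not\subset J.$$

In an irreducible representation of $A$ with kernel $J$, the algebra $B$ acts irreducibly on an
infinite dimensional subspace.
By Kadison's transitivity theorem, restriction to a four dimensional subspace maps a $C^*$-subalgebra
of $B$ onto $M_4$.
Since $C_0(I,M_4)$ is projective \cite{Lo}, evaluation at $1$ lifts to a $*$-homomorphism
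$\phi_0:C_0(I,M_4)\to B$.

Put $\mu=(1-|\lambda|^2)^{1/2}$, $v_1=1$ and $v_2=(g-\lambda)/\mu$.
Then $xv_k^*v_ly=\delta_{kl}xy$ for $x,y\in B$.
Hence $\phi(f\otimes e_{kl})=v_k\phi_0(f)v_l^*$ defines a cone outside $J$ on
$C_0(I,M_4)\otimes M_2$.
As $g=\lambda v_1+\mu v_2$, we can take $P=e_{11}\otimes e_{11}$ and $Q=e_{11}\otimes\eta\eta^*$,
where $\eta$ is the column vector with entries $\lambda,\mu$.
\end{proof}

\subsection{Small rotations}
Fix a cone $\phi$, and put
$$X_{ij}=e_{ij}-e_{ji}\in M_8,\qquad R_{ij}(s)=\phi(\exp(st_+X_{ij})),\quad i\neq j,\;s\in\R.$$
Let $\theta:[0,1]\to(0,\infty)$ be continuous.
We say that $k\in C([0,1],U(8))$ has \textit{rate} $\theta$ if it is conjugate in this group to
$t\mapsto\exp(t\theta(t)X_{12})$.
This holds for $k(t)=\exp(tY(t))$ if $Y$ is continuous and skew-adjoint with eigenvalues
$\pm i\theta(t),0,\ldots,0$, because vector bundles over an interval are trivial.

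Whenever $k(0)=1$, we extend $k$ by $1$ to $I$.
Any conjugating function extends to a unitary valued function on $I$ that equals $1$ near $-2$.
Therefore, for $k$ of rate $\theta$, the number
$$\Phi(\theta)=\chi(\phi(k))$$
depends only on $\theta$.
It is real because $k^{-1}$ also has rate $\theta$.

Let $e_1,\ldots,e_8$ be the standard basis of $\R^8$.
Consider paths of unit vectors $v(t)=e_1+tV(t)\in\R^8$, $0\leq t\leq1$, where $V$ is continuous and
small.
Let $S_v$ be the pointwise reflection in $v^\perp$, and put $W(v)=\pi(\phi(S_{e_1}S_v))$.
Suppose that $v'=e_1+tV'$ is another such path and that $V-V'$ vanishes nowhere.
Then $S_vS_{v'}$ is the rotation through $2\angle(v,v')$ in the plane spanned by $v+v'$ and $V-V'$,
and this plane is continuous on all of $[0,1]$.
Hence
\begin{equation}\label{kernel}
\tr(W(v)^*W(v'))=\Phi\bigl(2\angle(v,v')/t\bigr).
\end{equation}

Positive definite kernels on the infinite dimensional sphere are known to be regular without any
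continuity assumption \cite{ChR}.
Here only finitely many dimensions are available.
We use instead Lenz's configuration of mutually orthogonal circles (see \cite{Er}).

\begin{lemma}\label{limit}
The limit $\Phi_0=\lim_{\|\theta\|\to0}\Phi(\theta)$ exists.
\end{lemma}

\begin{proof}
Let $0<\theta'\leq\theta$ with $\|\theta\|$ small.
Define $\alpha$ and $\beta$ by
$$\cos^2(t\beta)=\cos(t\theta'/2),\qquad\cos(t\alpha)\cos(t\beta)=\cos(t\theta/2).$$
They are continuous on $[0,1]$ and satisfy $0<\alpha,\beta\leq\theta/2$.
At $t=0$ we have $\beta^2=\theta'^2/8$ and $\alpha^2=\theta^2/4-\theta'^2/8$.

Take three mutually orthogonal planes in $e_1^\perp$, and $n$ distinct unit vectors $w$ in each.
Form the paths $\cos(t\alpha)e_1+\sin(t\alpha)w$ for the first plane, and the paths
$\cos(t\beta)e_1+\sin(t\beta)w$ for the other two.
Let $x_1,x_2,x_3$ be the averages of $W$ over the three families.
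By \eqref{kernel},
$$\tr(x_1^*x_2)=\tr(x_1^*x_3)=\Phi(\theta),\qquad\tr(x_2^*x_3)=\Phi(\theta').$$
Two distinct paths in the same family give a rate at most $2\theta$.
So $\|x_j\|_2^2\leq m(\theta)+2/n$, where
$m(\theta)=\sup\{\Phi(\theta'');\;\|\theta''\|\leq2\|\theta\|\}$.
Expanding $\|x_2+x_3-2x_1\|_2^2\geq0$ and letting $n\to\infty$, we get
$$\Phi(\theta')\geq4\Phi(\theta)-3m(\theta).$$

Let $\Phi_0=\limsup_{\|\theta\|\to0}\Phi(\theta)$.
Given $\varepsilon>0$, choose a small $\theta$ with $\Phi(\theta)>\Phi_0-\varepsilon$ and
$m(\theta)<\Phi_0+\varepsilon$.
Then $\Phi(\theta')>\Phi_0-7\varepsilon$ whenever $\|\theta'\|\leq\min\theta$.
\end{proof}

\begin{lemma}\label{central}
There is a projection $z$ in the center of $\pi(U(A)_0)''$ such that $\tr(z)=\Phi_0$ and
\begin{equation}\label{rotation}
\lim_{s\to0}\|(\pi(R_{12}(s))-1)z\|_2=0.
\end{equation}
\end{lemma}

\begin{proof}
We have $\pi(R_{1j}(s))=W(\cos(st/2)e_1+\sin(st/2)e_j)$.
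If $s,s'\neq0$ are small and $(j,s)\neq(j',s')$, then \eqref{kernel} shows that the inner product of
$\pi(R_{1j}(s))$ and $\pi(R_{1j'}(s'))$ is $\Phi(\theta)$ for some $\theta\leq|s|+|s'|$.
Consider the weak cluster points of the families $\pi(R_{1j}(s))$ as $s\to0$, $s\neq0$.
By Lemma \ref{limit}, any two of them, equal or not, have inner product $\Phi_0$.
Therefore they all coincide.

Permuting coordinates, we see that $\pi(R_{ij}(s))$ has a weak limit $z_{ij}$ that does not depend
on $j$.
Since $R_{ji}(s)=R_{ij}(-s)$, we have $z_{ji}=z_{ij}=z_{ij}^*$.
So all the $z_{ij}$ are equal to one self-adjoint element $z$, and $\tr(z)=\Phi_0$.
Taking iterated limits in $R_{12}(s)R_{12}(s')=R_{12}(s+s')$ with $s,s'>0$ gives $z^2=z$.
Then
$$\|(\pi(R_{12}(s))-1)z\|_2^2=2\tr(z)-2\Re\tr(\pi(R_{12}(s))z)\to0.$$

Finally, $\pi(u)$ commutes with $z$ if $u$ commutes with one of $\phi(t_+X_{12})$,
$\phi(t_+X_{34})$, $\phi(t_+X_{56})$.
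These three elements have mutually orthogonal local units in the image of $\phi$.
By Lemma \ref{corners}, $z$ commutes with $\pi(U(A)_0)$.
\end{proof}

\begin{cor}\label{nonzero}
If $\chi$ does not vanish identically outside $G(J)$, then there are a cone outside $J$ and a non-zero
central projection $z$ of $\pi(U(A)_0)''$ that satisfy \eqref{rotation}.
\end{cor}

\begin{proof}
Take $g\in G\setminus G(J)$ with $\chi(g)\neq0$.
We may assume that the spectrum of $g$ modulo $J$ has at least four points.
Indeed, suppose that it is finite.
In an irreducible representation with kernel $J$, the element $g$ then has two eigenvalues
$\zeta\neq\zeta'$ of infinite multiplicity.
Choose orthonormal eigenvectors $\eta_1,\eta_2$ for $\zeta$ and $\eta'_1,\eta'_2$ for $\zeta'$.
Kadison's transitivity theorem gives $a\in A_\sa$ with $a\eta_k=k\eta'_k$ and $a\eta'_k=k\eta_k$.
On the span of $\eta_k$ and $\eta'_k$, the commutator $(g,e^{isa})$ has eigenvalues
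$1\pm iks|\zeta-\zeta'|+O(s^2)$.
These four numbers are distinct for small $s\neq0$, and Lemma \ref{basic},(1) allows us to replace
$g$ by such a commutator.

Take $\phi,P,Q$ from Lemma \ref{excision}, and put $b=\phi(t_+P)$.
Then
$$(g,e^{isb})=\phi(e^{ist_+Q}e^{-ist_+P}).$$
For small $s$ and $0\leq t\leq1$ we have $e^{istQ}e^{-istP}=\exp(tY_s(t))$, where $Y_s$ is continuous
and $Y_s=is(Q-P)+O(s^2)$.
The matrix $Y_s(t)$ is skew-adjoint and traceless, and it is supported on the two dimensional span of
the ranges of $P$ and $Q$.
Thus for small $s\neq0$ this path has a rate of size $O(|s|)$.
Lemma \ref{basic},(1) gives $\Phi_0\geq|\chi(g)|^2>0$, and Lemma \ref{central} applies.
\end{proof}

\section{Automatic continuity}
From here until the proof of Theorem \ref{main2} is complete, we fix $\chi\in\ex\Char(G)$ such that,
for every maximal ideal $J$, it takes a non-zero value outside $G(J)$.

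\begin{theorem}\label{automatic}
We have $|\chi(g)|\to1$ as $\|g-1\|\to0$.
\end{theorem}

Corollary \ref{nonzero} provides a cone outside each maximal ideal.
Hence there are finitely many of these cones $\phi_1,\ldots,\phi_m$, with projections $z_1,\ldots,z_m$,
such that the elements $\phi_j(t_+^2e_{11})$ generate $A$ algebraically as an ideal.
The $G$-conjugates of each $z_j$ are central in $\pi(U(A)_0)''$, and they have supremum $1$ because
$M$ is a factor.
Replacing the cones by suitable conjugates, we may therefore assume that $z=z_1\cdots z_m\neq0$.

For $g\in U(A)_0$, put $|g|_z=\|(\pi(g)-1)z\|_2$.
This function is subadditive and is invariant under conjugation by $U(A)_0$.
Let $\cA=c_0(\N,A)$ and $\cB=\ell^\infty(\N,A)$.
Let $L_\R$ be the set of $(a_n)\in\cA_\sa$ such that $|e^{is_na_n}|_z\to0$ for every bounded real
sequence $(s_n)$.
By Theorem \ref{Rouviere}, it is a real vector space.
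Its complexification $L=L_\R+iL_\R$ is invariant under conjugation by $U(\cB)_0$.

\begin{lemma}\label{linear}
We have $[\cA,\cB]\subset L$.
\end{lemma}

\begin{proof}
Let $F$ be the subspace of those elements of $\cA$ whose class in $\cA/L$ is fixed by $U(\cB)_0$.
It is invariant under $U(\cB)_0$.
As $\cB$ is spanned by $U(\cB)_0$, it suffices to show that $F=\cA$.
For this it is enough to prove
\begin{equation}\label{leftideal}
\cA\,\phi(t_+^2e_{11})\subset F
\end{equation}
for each $\phi=\phi_j$.
Indeed, conjugation then gives $\cA\phi_j(t_+^2e_{11})u^*\subset F$ for $u\in U(A)_0$, and these
spaces span $\cA$.

Choose $h\in C_0(I)_+$ that is supported in $[-1,1]$ and equals $1$ on $[0,1]$, and put
$c=\phi(he_{11})$.
On functions supported in $[-1,1]$, conjugation by a constant matrix in $U(8)$ is implemented by an
element of $U(A)_0$.
The $U(8)$-conjugates of a non-zero traceless matrix span all traceless matrices.
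Hence \eqref{rotation} shows that $sw\in L$ for $w=\phi(t_+e_{21})$ and every scalar sequence
$s\in c_0$.

Let $a\in\cA$, and put $x=(1-c)a\phi(t_+e_{12})$.
Then $wx=wx^*=0$.
So the real and imaginary parts of $x$ each have the form $s\sin b$, with $s\in c_0$, $b\in\cB_\sa$
and $wb=0$.
Since
$$2i(s\sin b)w=e^{ib}(sw)e^{-ib}-e^{-ib}(sw)e^{ib}\in L,$$
we obtain
\begin{equation}\label{offdiagonal}
(1-c)a\phi(t_+^2e_{11})=xw\in L,\qquad a\in\cA.
\end{equation}

Now put $a_{ij}=\phi(he_{i1})a\phi(t_+^2e_{1j})$.
These elements transform like the matrix units $e_{ij}$ under $U(8)$.
We have $a_{21}\in L$ by \eqref{offdiagonal}, applied to $\phi(he_{21})a$.
Hence $a_{11}-a_{kk}\in L$ for all $k$.
The elements $a_{11},a_{22},a_{33}$ have mutually orthogonal local units in the image of $\phi$, and
they have the same class in $\cA/L$.
Lemma \ref{corners} shows that this class is fixed by $U(\cB)_0$.
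Thus $ca\phi(t_+^2e_{11})=a_{11}\in F$, which together with \eqref{offdiagonal} proves
\eqref{leftideal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{automatic}]
Let $g_n=e^{ia_n}$ with $a_n\to0$, and let $u_n\in G$ be arbitrary.
For large $n$ we have $(g_n,u_n)=e^{ib_n}$ with $b_n=a_n*(-u_na_nu_n^*)$.
By \eqref{BCH} and Lemma \ref{linear}, the sequence $(b_n)$ belongs to $L_\R$.
Therefore $\|(\pi((g_n,u_n))-1)z\|_2\to0$.

The class of such pairs of sequences is invariant under conjugation by $G$.
So the same holds with any conjugate of $z$ in place of $z$.
By \eqref{average}, we get $\|\pi((g_n,u_n))-1\|_2\to0$.
Thus $\inf_u\Re\chi((g_n,u))\to1$, and Lemma \ref{basic},(2) finishes the proof.
\end{proof}

\section{The differential}
Let $\rho=\pi\otimes\overline\pi$, with values in $M\mathbin{\overline\otimes}\overline M$.
We denote the trace of this algebra by $\tr$ as well.
Then $\tr\circ\rho=|\chi|^2$ and $\|\rho(g)-1\|_2=\sqrt2\,\ell(g)$.
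In particular $\ell$ is subadditive, and $\rho$ is strongly continuous by Theorem \ref{automatic}.
The letter $C$ denotes constants that may change from line to line.

\subsection{A first modulus of continuity}

\begin{lemma}\label{Holder}
For $g,h\in G$ and $0<\kappa<1$, we have
$$\ell(g)^2\leq C\|g-1\|,\qquad\|\rho(g)-\rho(h)\|_1\leq C_\kappa\|g-h\|^\kappa.$$
\end{lemma}

\begin{proof}
Choose $\delta>0$ such that $\ell^2\leq1/4$ on the closed $\delta$-ball about $1$.
If $m\|g-1\|\leq\delta$, then every product of at most $m$ conjugates of $g$ lies in this ball.
By Lemma \ref{basic},(3), we can choose the factors successively so that each of them increases
$\ell^2$ by at least $\ell(g)^2/2-\varepsilon$, for any given $\varepsilon>0$.
Hence $m\ell(g)^2\leq1/2$, which gives the first inequality.

The Fourier series $|e^{is}-1|=\frac8\pi\sum_{k\geq1}(1-\cos ks)/(4k^2-1)$ shows that
$$\|\rho(g)-1\|_1=\frac8\pi\sum_{k\geq1}\frac{\ell(g^k)^2}{4k^2-1}.$$
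Since $\ell(g^k)^2\leq\min\{1,Ck\|g-1\|\}\leq(Ck\|g-1\|)^\kappa$, the second inequality follows.
\end{proof}

For each $a\in A_\sa$ there is a self-adjoint operator $H(a)$ affiliated with $M$, unique up to an
additive constant, such that
\begin{equation}\label{lift}
\pi(e^{ita})\in\T\,e^{itH(a)},\qquad t\in\R.
\end{equation}
Indeed, $t\mapsto\pi(e^{ita})$ is continuous as a map into $U(M)/\T$.
So the pairs $(t,\zeta\pi(e^{ita}))$ with $\zeta\in\T$ form a locally compact abelian extension of
$\R$ by $\T$.
It splits by Pontryagin duality, and Stone's theorem applies.

\subsection{Improving the exponent}
The exponent $1/2$ that we have obtained for $\ell$ just fails to make $H(a)$ integrable.
We improve it by using the fact that a class function is constant to first order in commutator
directions.

Let $q\in M$ be a projection, and put $\tilde q=q\otimes\overline q$.
Let $\Lambda$ be a set, and now let $\cB=\ell^\infty(\Lambda,A)$.
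Let $\cL_\R$ be the set of $(x_\lambda)\in\cB_\sa$ for which there are $C>0$ and $1/2<\alpha\leq1$
such that
\begin{equation}\label{good}
\|(\rho(e^{itx_\lambda})-1)\tilde q\|_2\leq C|t|^\alpha,\qquad\lambda\in\Lambda,\;t\in\R.
\end{equation}

\begin{lemma}\label{Lie}
The space $\cL=\cL_\R+i\cL_\R$ is a Lie ideal of $\cB$.
\end{lemma}

\begin{proof}
All estimates are uniform in $\lambda$, which we omit.
Since $e^{it(x+y)}=e^{itx}e^{ity}+O(t^2)$, the first inequality of Lemma \ref{Holder} shows that
$\cL_\R$ is a vector space.

Let $x$ satisfy \eqref{good}, let $a\in\cB_\sa$, and put $y=i[a,x]$.
Take $0<t\leq\sigma\leq1$, and put $D=\rho(e^{ity})-1$.
We have
$$\tr(\rho(e^{isx})D^*D)=2|\chi(e^{isx})|^2-|\chi(e^{isx}e^{ity})|^2-|\chi(e^{isx}e^{-ity})|^2.$$
For $t\leq|s|\leq\sigma$ and $u=e^{\pm i(t/s)a}$, we have $u(sx)u^*=sx\pm ty+O(t^2/|s|)$, and hence
$$\|e^{isx}e^{\pm ity}-ue^{isx}u^*\|\leq C(t^2/|s|+\sigma t).$$
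As $\chi$ is a class function, Lemma \ref{Holder} gives
\begin{equation}\label{flat}
|\tr(\rho(e^{isx})D^*D)|\leq C_\kappa(t^2/|s|+\sigma t)^\kappa.
\end{equation}
This also holds for $0<|s|\leq t$, because the left-hand side is at most $\|D\|_2^2\leq Ct$.

The Fej\'er mean
$$F=\frac1\sigma\int_{-\sigma}^\sigma\Bigl(1-\frac{|s|}\sigma\Bigr)\rho(e^{isx})\,ds$$
satisfies $0\leq F\leq1$ and $\|(1-F)\tilde q\|_2\leq C\sigma^\alpha$.
Integrating \eqref{flat}, we get
$\|DF\|_2^2\leq\tr(FD^*D)\leq C_\kappa(t^2/\sigma+\sigma t)^\kappa$.
Therefore
$$\|D\tilde q\|_2\leq\|DF\|_2+2\|(1-F)\tilde q\|_2
\leq C_\kappa(t^2/\sigma+\sigma t)^{\kappa/2}+C\sigma^\alpha.$$
Take $\sigma=t^\beta$ with $1/(2\alpha)<\beta<1$.
For $\kappa$ close to $1$, the exponents $\kappa(2-\beta)/2$, $\kappa(1+\beta)/2$ and $\alpha\beta$
all exceed $1/2$.
The left-hand side of \eqref{good} is even and bounded in $t$, so $y\in\cL_\R$.
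\end{proof}

\begin{lemma}\label{exponent}
There is $\alpha\in(1/2,1]$ such that $\ell(e^{ia})\leq C\|a\|^\alpha$ for all $a\in A_\sa$.
\end{lemma}

\begin{proof}
Since $A$ has no one dimensional representation, there are $x_1,\ldots,x_m\in A_\sa$ whose
commutators generate $A$ as an ideal.
Let $q$ be the infimum of the spectral projections $1_{[-K,K]}(H(x_j))$, with $K$ so large that
$\tr(q)>3/4$.
The constant families $x_j$ belong to $\cL$.

We recall Herstein's argument \cite{He} that this forces $[\cB,\cB]\subset\cL$.
The set $S=\{b\in\cB;\;[b,\cB]\subset\cL\}$ contains $\cL$.
It is a subalgebra, because $[bb',c]=[b,b'c]+[b',cb]$.
For $x,y\in\cL$ and $b,c\in\cB$, we have $[x,y]c=[x,yc]-y[x,c]\in S$, and then
$b[x,y]c=[b,[x,y]c]+[x,y]cb\in S$.
Hence $S=\cB$.

Let $Y=\{a-uau^*;\;a\in A_\sa,\;\|a\|\leq1,\;u\in G\}$.
Taking for $\Lambda$ the set of pairs $(a,u)$, we see that \eqref{good} holds uniformly on $Y$.
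Let $v=e^{ity}$ with $y\in Y$.
As $Y$ is invariant under conjugation by $G$, every conjugate $q'=\pi(u)q\pi(u)^*$ satisfies
$$2\bigl(\tr(q)^2-|\tr(\pi(v)q')|^2\bigr)=\|(\rho(v)-1)(q'\otimes\overline{q'})\|_2^2
\leq C|t|^{2\alpha}.$$
So there is $\zeta(q')\in\T$ with $\|(\pi(v)-\zeta(q'))q'\|_2\leq C|t|^\alpha$.
Since $\tr(q\wedge q')>1/2$, we have $|\zeta(q')-\zeta(q)|\leq C|t|^\alpha$.
Thus $\tr(|\pi(v)-\zeta(q)|^2q')\leq C|t|^{2\alpha}$ for all $q'$, and \eqref{average} gives
$$\ell(e^{ity})\leq\|\pi(v)-\zeta(q)\|_2\leq C|t|^\alpha,\qquad y\in Y.$$

Finally let $\|a\|\leq1$, and let $t$ be so small that $\ell(e^{ita})^2\leq1/2$.
Lemma \ref{basic},(3) gives $\ell(e^{ita})\leq\sup_u\ell((e^{ita},u))$.
We have $(e^{ita},u)=e^{it(a-uau^*)}+O(t^2)$ uniformly in $a$ and $u$.
So the last display and Lemma \ref{Holder} yield $\ell(e^{ita})\leq C|t|^\alpha+C|t|$.
\end{proof}

\begin{theorem}\label{differential}
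There is $1<r<2$ such that $H(a)\in L^r(M)$ for all $a\in A_\sa$.
With the normalization $\tr(H(a))=0$, the map $H:A_\sa\to L^r(M)$ is bounded and linear.
Moreover $H(uau^*)=\pi(u)H(a)\pi(u)^*$ for $u\in G$, and
\begin{equation}\label{local}
e^{iH(a)}e^{iH(b)}=e^{iH(a*b)}
\end{equation}
for all $a,b$ in a fixed ball about $0$.
\end{theorem}

\begin{proof}
Let $\|a\|\leq1$, and let $\mu$ be the spectral distribution of $H(a)$.
By Lemma \ref{exponent},
$$\iint(1-\cos t(x-y))\,d\mu(x)d\mu(y)=\ell(e^{ita})^2\leq\min\{1,C|t|^{2\alpha}\}.$$
Take $1<r<2\alpha$, and integrate against $t^{-1-r}dt$ on $(0,\infty)$.
This gives $\iint|x-y|^rd\mu(x)d\mu(y)\leq C$.
Hence $H(a)\in L^r(M)$, and after normalization $\|H(a)\|_r\leq C$ by Jensen's inequality.

Homogeneity and equivariance follow from uniqueness in \eqref{lift}.
The map $t\mapsto\rho(e^{ita})$ has derivative $i(H(a)\otimes1-1\otimes\overline{H(a)})$ at $0$ in
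$L^1$.
Lemma \ref{Holder} with $\kappa>1/2$ gives
$\|\rho(e^{ita})\rho(e^{itb})-\rho(e^{it(a+b)})\|_1=o(t)$.
Differentiating and applying $\mathrm{id}\otimes\tr$, we see that $H$ is additive.

For self-adjoint $x,y\in L^1(M)$ we have Duhamel's formula
\begin{equation}\label{Duhamel}
e^{ix}-e^{iy}=i\int_0^1e^{isx}(x-y)e^{i(1-s)y}\,ds.
\end{equation}
It shows that $V(t)=e^{iH(a)}e^{itH(b)}$ and $W(t)=e^{iH(a*(tb))}$ are differentiable in $L^1(M)$.
It also gives $\tr(V^*V')=\tr(W^*W')=0$, because $\tr\circ H=0$.
By \eqref{lift}, $V(t)=c(t)W(t)$ for a scalar $c(t)=\tr(W(t)^*V(t))$.
Then $c'=c\tr(W'^*W)+c\tr(V^*V')=0$ and $c(0)=1$, which proves \eqref{local}.
\end{proof}

\section{The classification}
We use the notation of Section 2.3.

\begin{lemma}\label{bidual}
The map $H$ extends to a linear map $A^{**}_\sa\to L^r(M)$ that is continuous on bounded sets from
the strong topology to the norm topology.
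The extension satisfies \eqref{local}, and it sends unitarily conjugate elements to unitarily
conjugate elements.
It vanishes on the center and on the properly infinite part of $A^{**}$.
\end{lemma}

\begin{proof}
Extend $H$ complex linearly.
Since $L^r(M)$ is reflexive, the second adjoint of $H$ takes values in $L^r(M)$, and the first adjoint
maps the unit ball to a weakly compact subset of $A^*$.
By Akemann's theorem \cite{Ak}, a bounded strong$^*$ null net in $A^{**}$ converges to zero uniformly
on each such set.
This proves the continuity.
Now \eqref{local} extends by the Kaplansky density theorem and \eqref{Duhamel}.
It implies $H(e^{ib}ae^{-ib})=e^{iH(b)}H(a)e^{-iH(b)}$ for small $b$, and these $e^{ib}$ generate
$U(A^{**})$.

Equivariance under $G$ also extends.
So if $a$ is central, then $H(a)$ is a scalar of trace zero.

Write the unit of the properly infinite part as $e_1+e_2+e_3$, with each $e_i$ equivalent to that unit.
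A self-adjoint element $a$ supported under $e_i+e_j$, $i\neq j$, has a sequence of unitary conjugates
$a_n$ with mutually orthogonal supports.
Hence $\|H(a)\|_r=\|H(a_n)\|_r\to0$.
Such elements span the properly infinite part.
\end{proof}

Suppose that $N\neq0$, and let $\Omega$ be the spectrum of $Z$.
Each $\omega\in\Omega$ gives a tracial state $\omega\circ E$ of $N$, and hence of $A$.
So $\chi_\xi$ and $d_\xi$ are defined for $\xi$ in
$\Xi=\bigsqcup_{p,q\geq0}\Omega^p\times\Omega^q$, and their values depend continuously on $\xi$.

\begin{lemma}\label{mixture}
If $N\neq0$, there is a Radon probability measure $\nu$ on $\Xi$ such that
$$\tr(e^{iH(a)})=\int_\Xi e^{-id_\xi(a)}\chi_\xi(e^{ia})\,d\nu(\xi),\qquad a\in A_\sa.$$
\end{lemma}

\begin{proof}
Let $\cP=\{z_1,\ldots,z_n\}$.
The group $K_{\cP,k}$ is simply connected.
By \eqref{local}, it has a representation $\sigma$ in $U(M)$ with $\sigma(e^{ia})=e^{iH(a)}$ for
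$a\in\fk_{\cP,k}$.
These representations are compatible as $\cP$ and $k$ vary.

Let $R$ be the hyperfinite II$_1$ factor with trace $\tau$, and regard $\bigcup_kK_{\cP,k}$ as a dense
subgroup of $U(R)^n$.
We claim that $\sigma$ is continuous for the $2$-norms.
If $u\in SU(2^k)$ has principal argument $b$, then $\Tr(b)=2\pi m$ with $m\in\Z$.
Shifting $|m|$ eigenvalues of $b$ by $\mp2\pi$, we get a traceless $a$ with $u=e^{ia}$,
$\|a\|\leq3\pi$ and $\|a-b\|_2^2\leq2\pi\|b\|_2$.
Thus $\|a\|_2\to0$ as $\|u-1\|_2\to0$, uniformly in $k$.
On bounded subsets of $\bigcup_kz_jM_{2^k}$, convergence in $2$-norm is strong convergence in $N$.
So the claim follows from Lemma \ref{bidual}.
As the metrics are bi-invariant, $\sigma$ extends continuously to $U(R)^n$.

By Theorem \ref{EI}, the algebra generated by each of the $n$ commuting copies of $U(R)$ is a direct
sum of factors with characters $\tau^p\overline\tau^q$.
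A trace is multiplicative across commuting finite factors.
Therefore $\tr\circ\sigma$ is a countable convex combination of the functions
$$(u_1,\ldots,u_n)\mapsto\prod_{j=1}^n\tau(u_j)^{p_j}\overline{\tau(u_j)}^{q_j}.$$
Choose $\omega_j\in\Omega$ with $\omega_j(z_j)=1$, and repeat it $p_j$ times in the first part of a
tuple and $q_j$ times in the second.
We obtain a probability measure $\nu_\cP$ on $\Xi$ such that
\begin{equation}\label{traceless}
\tr(e^{iH(a)})=\int_\Xi\chi_\xi(e^{ia})\,d\nu_\cP(\xi),\qquad a\in\bigcup_k\fk_{\cP,k}.
\end{equation}

Restriction to the diagonal copy of $U(R)$ and the uniqueness in Theorem \ref{EI} show that
$\nu_\cP(\Omega^p\times\Omega^q)$ does not depend on $\cP$.
So the net $(\nu_\cP)$, directed by refinement, has a probability measure $\nu$ as a weak cluster point.
Then \eqref{traceless} holds with $\nu$ in place of $\nu_\cP$ for every $\cP$.
By Lemma \ref{approximation},(1) and Lemma \ref{bidual}, it holds for all $a\in N_\sa$ with $E(a)=0$.
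For $a\in A_\sa$ with component $a_N$ in $N$, we apply this to $a_N-E(a_N)$, which has the same image
under $H$ as $a$.
\end{proof}

\begin{lemma}\label{single}
There is a tuple $\xi$ in $T(A)$ such that $\tr(e^{iH(a)})=e^{-id_\xi(a)}\chi_\xi(e^{ia})$ for all
$a\in A_\sa$ in a ball about $0$.
\end{lemma}

\begin{proof}
If $N=0$, then $H=0$ and we take the empty tuple.
Otherwise let $a$ be small, let $a_j$ be finitely many $G$-conjugates of $a$, and let $c_j\geq0$ have
sum $1$.
By \eqref{BCH}, every $d_\xi$ vanishes on $(-a_j)*a_k$.
Hence \eqref{local} and Lemma \ref{mixture} give
$$\Bigl\|\sum_jc_je^{iH(a_j)}\Bigr\|_2^2=\int_\Xi\sum_{j,k}c_jc_k\chi_\xi(e^{-ia_j}e^{ia_k})\,d\nu(\xi)
\geq\int_\Xi|\chi_\xi(e^{ia})|^2\,d\nu(\xi).$$
The inequality holds because each $\chi_\xi$ is a character of $G$.
By \eqref{average}, the infimum of the left-hand side is $|\tr(e^{iH(a)})|^2$.
So the integrand in Lemma \ref{mixture} has variance zero.
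Being continuous, it equals its mean at every point of the support of $\nu$.
Any point of this support will do.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
In view of Lemma \ref{products}, it remains to show that the character $\chi$ fixed in Section 4 is
standard.
Take $\xi$ from Lemma \ref{single}, and put $H'(a)=H(a)+d_\xi(a)$.
Near $t=0$, the function $\tr(e^{itH'(a)})$ agrees with $\chi_\xi(e^{ita})$, which is the Fourier
transform of a compactly supported measure.
So $H'(a)$ has the moments of that measure, and hence is bounded.
By \eqref{BCH} and \eqref{local}, for $a_1,\ldots,a_n\in A_\sa$ and small $t$ we have
$$\tr(e^{itH'(a_1)}\cdots e^{itH'(a_n)})=\chi_\xi(e^{ita_1}\cdots e^{ita_n}).$$
Both sides are entire in $t$, so the equality holds for $t=1$.
Therefore there is a trace preserving normal embedding $\Theta:P_\xi\to M$ with
$\Theta(\pi_\xi(e^{ia}))=e^{iH'(a)}$.

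Put $\pi'=\Theta\circ\pi_\xi$.
By \eqref{lift}, the representations $\pi$ and $\pi'$ agree up to scalars on $U(A)_0$.
Hence they agree on $DU(A)_0$.
We finish by the argument used for disconnected groups in \cite[Section 6]{EI}.
For $g\in G$, put $\gamma(g)=\pi'(g)^*\pi(g)$.
Since $DU(A)_0$ is normal in $G$, the unitary $\gamma(g)$ commutes with $\pi(DU(A)_0)$.
By Lemma \ref{products}, it then commutes with $\Theta(P_\xi)$.
It follows that $\gamma$ is a representation of $G/DU(A)_0$.

The factor $M$ is generated by the commuting algebras $\Theta(P_\xi)$ and $\gamma(G)''$, so both of
them are factors.
Thus $\psi=\tr\circ\gamma$ is indecomposable, the traces in $\xi$ are extreme by Lemma \ref{products},
and $\chi=\psi\chi_\xi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Here the only maximal ideal is $J=0$, and $G(J)=\T$.
An indecomposable character is multiplicative on the center.
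So if it vanishes outside $\T$, it is one of the functions $\widetilde\omega$.

Conversely, the GNS representation of $\widetilde\omega$ generates a twisted group von Neumann algebra
of $G/\T$.
This is a factor provided that all non-trivial conjugacy classes of $G/\T$ are infinite.
Suppose that the class of $g$ is finite.
By connectedness, $(g,e^{ita})\in\T$ for all $t\in\R$ and $a\in A_\sa$.
Hence $gag^*=a+c$ for a scalar $c$, and comparing spectra gives $c=0$.
So $g$ is central in $A$, that is, $g\in\T$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{continuous}]
A continuous character is non-zero on a neighborhood of $1$, and no $G(J)$ contains such a
neighborhood.
So a continuous indecomposable character is standard.
Its factor $\psi=\chi/\chi_\xi$ is continuous near $1$, and hence everywhere.
\end{proof}

\begin{proof}[Proof of Corollary \ref{rigidity}]
(1) The $C^*$-algebra $R$ is simple with a unique tracial state, and $U(R)$ is connected and perfect
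\cite{Br}.
So $\psi=1$ in Theorem \ref{main1}, and we select the characters that are trivial on $\T$.
The second assertion holds because a finite factor representation is determined by its character up to
quasi-equivalence.

(2) We must show that every $\psi\in\Hom(U(A)_0,\T)$ is trivial.
By Theorem \ref{Rouviere}, the map $a\mapsto\psi(e^{ia})$ is a homomorphism on $A_\sa$.
It is trivial on the elements $a-uau^*$ with $u\in U(A)_0$, and hence on all self-adjoint sums of
commutators.
By Pop's theorem \cite{Po}, every element of a unital $C^*$-algebra without tracial states is a sum of
commutators.
\end{proof}

\begin{example}
The Jiang--Su algebra $\mathcal Z$ has a unique tracial state $\tau$ and a connected unitary group,
and $\tau(K_0(\mathcal Z))=\Z$ (see \cite{JS}).
The determinant of de la Harpe and Skandalis \cite{HS} gives a homomorphism
$\Delta:U(\mathcal Z)\to\T$ with $\Delta(e^{ia})=e^{i\tau(a)}$.
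The differential of any continuous homomorphism into $\T$ is a multiple of $\tau$, and restriction to
the scalars shows that the multiple is an integer.
Hence the continuous indecomposable characters of $U(\mathcal Z)$ are exactly
$$\Delta^n\tau^p\overline\tau^q,\qquad n\in\Z,\quad p,q\geq0.$$
This settles the test case proposed in \cite{EI}.
\end{example}

\begin{example}\label{BH}
Let $A=B(\ell^2)$.
As in the proof of Corollary \ref{rigidity},(2), the only standard character is $1$.
So every other indecomposable character of the discrete group $U(\ell^2)$ is supported on the compact
perturbations of scalars.
There are many characters with such support.
If $\varphi$ is a positive trace on a proper operator ideal $\mathcal I$, then $e^{\varphi(u-1)}$ is
positive definite on $U(\ell^2)\cap(1+\mathcal I)$ by Schoenberg's theorem.
Its extension by zero is a character of $U(\ell^2)$.
Here $\varphi$ may be the usual trace or a Dixmier trace.
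\end{example}

\end{document}
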